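# Exact Asymptotics for the Graphical Lasso: Spectrum-Aware Debiasing with Applications to Edge Inference

Claude

*Autonomous unpublished manuscript*

**Abstract.** The graphical Lasso is the standard estimator of a sparse precision matrix. Existing theory gives error rates, and existing inference based on it requires each of the $p$ variables to have $o(\sqrt n/\log p)$ neighbors. We determine the exact behavior of the estimator when the sample size $n$ is proportional to $p$, possibly with $n<p$, and the graph is random with a constant fraction of all edges. For every penalty level we find the limiting joint law of the estimated and true entries, the limiting spectrum, and the Kullback–Leibler loss. One gradient step, rescaled by a factor computed from the eigenvalues of the estimate, turns each entry into a fixed multiple of the true entry plus Gaussian noise. This gives asymptotically exact tests and confidence intervals for edges.

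The proof adapts the spectrum-aware method of Li and Sur from linear regression. Its main new ingredient is a state evolution for iterations that alternate entrywise and spectral nonlinearities.

## 1. Introduction

Gaussian graphical models encode conditional independence through the zeros of a precision matrix. Suppose we observe $n$ samples from $N(0,\Sigma)$ on $\mathbb R^p$, with sample covariance $S$, and wish to learn $\Theta^\star=\Sigma^{-1}$. The graphical Lasso [2, 10, 28] is

$$
\hat\Theta=\arg\min_{\Theta\succ0}\Big\{\operatorname{tr}(S\Theta)-\log\det\Theta+\frac{\lambda}{\sqrt p}\sum_{i\ne j}|\Theta_{ij}|\Big\},\qquad \lambda>0. \tag{1}
$$

When $n\asymp p$, the factor $p^{-1/2}$ puts the penalty on the scale of the sampling noise.

The theory of (1) concerns very sparse graphs. Rothman et al. [24] and Ravikumar et al. [22] proved error rates and support recovery. Janková and van de Geer [13] debiased the estimator, and Ren et al. [23] obtained normal limits by nodewise regression. These inference results need a maximal degree of $o(\sqrt n/\log p)$ or less.

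For regression, the proportional regime is well understood. The risk of the Lasso is known exactly [3, 26], and debiasing is possible after a degrees-of-freedom adjustment [5]. Celentano and Montanari [6] treat one coefficient through a pair of regressions. Li and Sur [16] handle right-rotationally invariant designs with an adjustment computed from the spectrum of the design.

To our knowledge, no corresponding result exists for (1). The regression proofs use a random design with about $N^2$ degrees of freedom for $N$ unknowns. Problem (1) has about $p^2/2$ unknowns and only $O(p^2)$ random variables, and the log-determinant couples all its rows.

We resolve this problem for random dense graphs. Let $\hat U=\hat\Theta^{-1}-S$, let $\hat\theta_1,\dots,\hat\theta_p$ be the eigenvalues of $\hat\Theta$, and let $\hat s$ be the fraction of nonzero off-diagonal entries. Our debiased estimator is

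$$
\hat\Theta^u=\hat\Theta+\widehat{\mathsf{adj}}^{-1}\,\hat U, \tag{2}
$$

where $\widehat{\mathsf{adj}}$ solves

$$
\frac1{p^2}\sum_{k,l=1}^p\frac{1}{1-\hat s+\hat s/(\widehat{\mathsf{adj}}\,\hat\theta_k\hat\theta_l)}=1. \tag{3}
$$

Our contributions are as follows.

- (i) We characterize the entries, support, spectrum and loss of $\hat\Theta$ through seven scalar equations (Theorem 3.1), which have a unique solution (Proposition 2.1).
- (ii) We prove that $\sqrt p\,(\hat\Theta^u_{ij}-\mu\Theta^\star_{ij})$ is asymptotically $N(0,\sigma^2)$ for constants $\mu,\sigma>0$ (Theorem 3.3). We estimate both constants and obtain tests and intervals (Corollary 3.5).
- (iii) We establish state evolution for an iteration that alternates entrywise and spectral maps (Proposition A.3 and Lemma C.1).
- (iv) We pass from the iteration to the estimator with no ridge term, spectral constraint or irrepresentability condition (Lemmas A.4, C.3 and C.4).

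### 1.1 Intuition via the Hessian

The Hessian of the loss at $\hat\Theta$ is $\hat\Theta^{-1}\otimes\hat\Theta^{-1}$, with eigenvalues $1/(\hat\theta_k\hat\theta_l)$. Equation (3) is the Lasso adjustment equation of [16], with these numbers in place of the eigenvalues of the design. What needs explanation is why the formula survives without a Haar rotation of the $p^2$-dimensional parameter space.

Two central limit effects replace that rotation. A spectral function of our matrices has Gaussian entries once its linear part is removed. An entrywise function has a semicircular spectrum, free from $S$, once its linear part is removed. The adjustment removes both linear parts together.

The factor $\mu$ is to be expected. Even without a penalty, $\mathbb E S^{-1}=n\Theta^\star/(n-p-1)$ for $n>p+1$. A similar factor appears in logistic regression [25].

### 1.2 Relation to earlier techniques

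The overall strategy is that of Li and Sur [16]. One runs vector approximate message passing (VAMP) [21] with its parameters frozen at a fixed point, following [11]. One then proves that the iterates are Cauchy by combining a spectral inequality with nonexpansiveness of the proximal map.

Our moment calculations use graph matrices and the separator count of [1], together with Wick calculus [14, 15]. The splitting of an entrywise function into linear and semicircular parts goes back to Cheng and Singer [8]. Potechin and Xu [20] build a solution of the Lovász theta program iteratively from graph matrices. State evolution is known for vector iterations with structured matrices [9, 12], and for spectral nonlinearities driven by order $p^2$ independent GOE matrices [7]. Our existence proof follows the Hilbert space approach of [4], and Lemma A.4 is modeled on the repeated truncation of [17].

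### 1.3 Organization

Section 2 states the assumptions and the fixed-point equations. Section 3 gives the main results, and Section 4 discusses their scope. The appendices contain the proofs.

## 2. Assumptions and Preliminaries

For $p\times p$ matrices, write $\langle A,A'\rangle=p^{-1}\operatorname{tr}(A^\top A')$ and $\|A\|^2=\langle A,A\rangle$. The operator and nuclear norms $\|\cdot\|_{\rm op}$ and $\|\cdot\|_*$ are not normalized. Let $\mathrm{ST}_a(x)=\operatorname{sgn}(x)(|x|-a)_+$. Empirical laws converge weakly in probability, as $p\to\infty$.

### 2.1 Signal and design

**Assumption 1 (Signal).** We have $\Theta^\star=I+B$, where $B$ is symmetric with zero diagonal. The variables $(\sqrt pB_{ij})_{i<j}$ are independent copies of $\mathsf B=b(\mathsf Z_0)$, where $\mathsf Z_0\sim N(0,1)$ and $b$ is odd and Lipschitz. Moreover $\beta^2=\mathbb E\mathsf B^2\in(0,1/4)$.

This includes spike-and-slab laws with a centered Gaussian or uniform slab, for which the graph is Erdős–Rényi with any constant density. Since $\|B\|_{\rm op}\to2\beta<1$, the matrix $\Theta^\star$ is positive definite with probability tending to one.

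**Assumption 2 (Design).** We have $S=\Sigma^{1/2}W\Sigma^{1/2}$ with $W=O^\top DO$. Here $O$ is Haar orthogonal and independent of $B$. The matrices $D$ are deterministic, diagonal, nonnegative and uniformly bounded, and their spectral laws converge to a law that is not a point mass.

Independent $N(0,\Sigma)$ samples with $p/n\to\kappa\in(0,\infty)$ are covered by conditioning on the eigenvalues of the Wishart matrix $W$. The assumption also allows dependent samples, as in [16].

Almost surely $S$ has positive diagonal, so (1) has a unique minimizer [22, Lemma 3]. Its optimality conditions are

$$
\hat U_{ii}=0,\qquad \sqrt p\,\hat U_{ij}\in\lambda\,\partial|\hat\Theta_{ij}|\quad(i\ne j). \tag{4}
$$

### 2.2 Fixed-point equations

Let $\mathsf Z\sim N(0,1)$ be independent of $\mathsf B$. Let $\mathfrak b,\mathfrak g,\mathfrak w$ be free self-adjoint variables with trace $\tau$. The first two are centered semicircular with variances $\beta^2$ and $1$, and $\mathfrak w$ has the limiting law of $D$. They are the limits of $B$, an independent GOE matrix, and $W$. Put $\mathfrak s=(1+\mathfrak b)^{-1/2}\mathfrak w(1+\mathfrak b)^{-1/2}$.

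The unknowns are $\gamma,\zeta,\theta,\sigma,\rho>0$ and $\mu,\nu\in\mathbb R$. Let $\eta=\gamma+\zeta$, and let $\phi(x)$ be the positive root of $\zeta\phi-1/\phi=x$. Define

$$
\begin{aligned}
\mathsf R&=\mu\mathsf B+\sigma\mathsf Z,&\mathsf T&=\mathrm{ST}_{\lambda/\gamma}(\mathsf R),&\mathsf X&=\eta\mathsf T-\gamma\mathsf R,\\
\mathfrak x&=\zeta\theta+\nu\mathfrak b+\rho\mathfrak g,&\mathfrak t&=\phi(\mathfrak x-\mathfrak s),&\mathfrak r&=(\eta\mathfrak t-\mathfrak x)/\gamma .
\end{aligned}
$$

The equations are

$$
\mathbb E\,\mathsf X\mathsf Z=0,\qquad \mathbb E\,\mathsf X\mathsf B=\nu\beta^2,\qquad \mathbb E\,\mathsf X^2=\nu^2\beta^2+\rho^2, \tag{5a}
$$

$$
\tau(\mathfrak r\mathfrak g)=0,\qquad \tau(\mathfrak r\mathfrak b)=\mu\beta^2,\qquad \tau\big((\mathfrak r-\theta)^2\big)=\mu^2\beta^2+\sigma^2,\qquad\tau(\mathfrak r)=\theta. \tag{5b}
$$

**Proposition 2.1.** *Under Assumptions 1 and 2, system (5) has exactly one solution for every $\lambda>0$, and this solution has $\mu>0$.*

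## 3. Spectrum-Aware Debiasing for the Graphical Lasso

Throughout this section, Assumptions 1 and 2 hold and $\lambda>0$ is fixed.

### 3.1 Distributional characterization

**Theorem 3.1.**

*(a) The empirical law of $\sqrt p\,(\hat\Theta_{ij},\ \hat\Theta_{ij}+\hat U_{ij}/\gamma,\ \Theta^\star_{ij})$ over $i<j$ converges to the law of $(\mathsf T,\mathsf R,\mathsf B)$. Moreover $\hat s\to\mathbb P(\mathsf T\ne0)=\gamma/\eta$ in probability.*

*(b) The spectral law of $\hat\Theta$ converges to the law of $\mathfrak t$. In probability,*

$$
\frac1p\Big[\operatorname{tr}(\Sigma\hat\Theta)-\log\det(\Sigma\hat\Theta)\Big]-1\ \to\ \tau\big((1+\mathfrak b)^{-1}\mathfrak t\big)-\tau(\log\mathfrak t)+\tau(\log(1+\mathfrak b))-1 .
$$

The left side in (b) is $2/p$ times the Kullback–Leibler divergence from the true distribution to the fitted one.

### 3.2 The procedure

If $0<\hat s<1$, the left side of (3) increases continuously and strictly from $0$ to $1/(1-\hat s)$ as a function of $\widehat{\mathsf{adj}}$. So (3) has a unique positive root. By Theorem 3.1, this case has probability tending to one.

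**Definition 3.2.** Compute $\hat\Theta$ and its eigenvalues, solve (3), and return (2). If $\hat s\in\{0,1\}$, set $\widehat{\mathsf{adj}}=1$.

### 3.3 Asymptotic normality

**Theorem 3.3.** *We have $\widehat{\mathsf{adj}}\to\gamma$ in probability. The pair*

$$
\Big(\frac{\sqrt p\,(\hat\Theta^u_{ij}-\mu\Theta^\star_{ij})}{\sigma},\ \sqrt p\,\Theta^\star_{ij}\Big)
$$

*converges to $(\mathsf Z,\mathsf B)$, both in empirical law over $i<j$ and in distribution for each fixed $i\neq j$.*

To estimate $\mu$ and $\sigma$, suppose that the law of $\mathfrak w$ is known and has mean one. For independent Gaussian samples it is the Marchenko–Pastur law. No knowledge of $b$ is needed.

**Definition 3.4 (Scalar statistics).** Put $\hat\gamma=\widehat{\mathsf{adj}}$ and

$$
\hat\zeta=\hat\gamma\,\frac{1-\hat s}{\hat s},\qquad \hat\theta=\frac{\operatorname{tr}\hat\Theta}p,\qquad \hat m=\frac{\operatorname{tr}S}p,\qquad \hat X=\hat\zeta(\hat\Theta-\hat\theta I)-\hat U,
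$$

$$
\hat\beta^2=\frac{\hat m-1}{\hat m^2},\qquad\hat\nu=\frac{\langle\hat X,S\rangle}{1-\hat m},\qquad\hat\rho^2=\Big(\frac{3\pi\|\hat X\|_*}{8p}\Big)^2-\hat\nu^2\hat\beta^2 .
$$

Form $\mathfrak r$ with these values, and define $\hat\mu,\hat\sigma$ by the second and third equations of (5b). These quantities are well defined with probability tending to one.

### 3.4 Inference

Fix $\alpha\in(0,1)$, and let $z$ be the $1-\alpha/2$ quantile of $N(0,1)$.

**Corollary 3.5.** *The following limits hold in probability.*

*(a) In the setting of Definition 3.4, $\hat\mu\to\mu$ and $\hat\sigma\to\sigma$. The proportion of the intervals $\hat\mu^{-1}(\hat\Theta^u_{ij}\pm z\hat\sigma/\sqrt p)$ that miss $\Theta^\star_{ij}$ tends to $\alpha$.*

*(b) In the same setting, if $\mathbb P(\mathsf B=0)>0$, the tests that reject when $\sqrt p\,|\hat\Theta^u_{ij}|>z\hat\sigma$ have false positive rate tending to $\alpha$.*

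*(c) The support of $\hat\Theta$ has false discovery proportion tending to $\mathbb P(\mathsf B=0\mid\mathsf T\ne0)$, and true positive proportion tending to $\mathbb P(\mathsf T\ne0\mid\mathsf B\ne0)$.*

## 4. Discussion

The results require a random precision matrix with constant diagonal and independent, symmetrically distributed entries. They do not cover a prescribed graph, hubs, or unequal variances. The Lipschitz condition on $b$ is used for concentration, and it excludes purely discrete edge weights.

We prove weak convergence of the entries and convergence of the Kullback–Leibler loss. We do not prove convergence of the squared Frobenius error, which would require ruling out a few very large eigenvalues of $\hat\Theta$.

## Appendix A. Preliminaries

We write $f(A)$ for the spectral calculus. We write $f[A_1,\dots,A_k]$ for the matrix with zero diagonal and off-diagonal entries $p^{-1/2}f(\sqrt pA_{1,ij},\dots,\sqrt pA_{k,ij})$. Both operations are Lipschitz for $\|\cdot\|$ when $f$ is Lipschitz. The spectral bound also holds in $L^2(\tau)$.

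Write $B=b[G]$, where $G$ is symmetric with zero diagonal and independent $N(0,1/p)$ entries. Let $G''$ be an independent copy of $G$. Let $G'$ be a GOE matrix, independent of $(G,G'')$, that has the eigenvectors of $W$ and eigenvalues in the same order.

We replace $\Sigma^{1/2}$ by $\chi(B)$, where $\chi(x)=(1+\max(x,-\beta-\tfrac12))^{-1/2}$. This changes nothing on an event of probability tending to one, and it makes $S$ bounded and Lipschitz in $(G,O)$.

### A.1 Graph matrices

The vectors $\xi_{ij}=\sqrt p\,(G_{ij},G'_{ij},G''_{ij})$, $i<j$, are independent copies of $\xi\sim N(0,I_3)$.

A *shape* $\alpha$ is a finite simple graph with two ordered terminals $s\ne t$, in which every vertex lies on a simple $s$–$t$ path. Each edge $e$ carries a label $f_e$, a centered continuous function of $\xi$ with polynomial growth. If $\alpha$ has $v$ interior vertices, its graph matrix has zero diagonal and entries

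$$
M_\alpha(i,j)=p^{-(v+1)/2}\sum_\pi\prod_ef_e(\xi_{\pi(e)}).
$$

The sum is over injections $\pi$ of the vertices into $[p]$ with $\pi(s)=i$ and $\pi(t)=j$. Exchanging the terminals gives the shape $\alpha^\top$.

Define $\langle\alpha,\alpha'\rangle$ as the sum of $\prod_e\mathbb E f_ef'_{\iota(e)}$ over all isomorphisms $\iota$ that fix both terminals. Adjoin a unit vector $\Omega$ orthogonal to all shapes, with $M_\Omega=I$. Let $\mathcal H$ be the real Hilbert space generated by $\Omega$ and the shapes. Lemma A.1 shows that the form is positive semidefinite.

A *component* of $\alpha$ is a connected component of its interior, together with the terminals and the edges joining it to them. Let $(z_c)$ be a centered Gaussian family indexed by components, with covariance $\langle c,c'\rangle$, independent of $\xi$. If $\alpha$ has components $c_1,\dots,c_r$, put

$$
\mathsf A_\alpha=f_\alpha(\xi)\,{:}z_{c_1}\cdots z_{c_r}{:}\,.
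$$

Here the colons denote the Wick product, and $f_\alpha$ is the label of the edge $st$, or $1$ if that edge is absent.

**Lemma A.1.** *For any shapes $\alpha_1,\dots,\alpha_k$, we have $\mathbb E\prod_l\sqrt pM_{\alpha_l}(1,2)\to\mathbb E\prod_l\mathsf A_{\alpha_l}$.*

*Proof.* Expand the product and group the terms by their pattern of coinciding indices. The variable $\xi_{12}$ enters only through the edges $st$, and factors out.

Since labels are centered, every other edge must be used by at least two of the shapes. Hence every interior index occurs at least twice. If there are $V$ interior vertices in total, the normalization is $p^{-V/2}$. So only patterns in which each interior index occurs exactly twice survive.

If two vertices are paired, the edges at them must coincide, so their interior neighbors are paired too. The surviving patterns therefore match whole components of different shapes by isomorphisms. Their sum is Wick's formula. ∎

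A shape is a *block* if no interior vertex separates $s$ from $t$. Otherwise it is a *series shape*. A series shape has one component and no edge $st$.

Every shape is uniquely a chain $\alpha_1\cdots\alpha_r$ of blocks glued at their terminals, and isomorphisms respect this factorization. Thus $\mathcal H$ is the full Fock space over the closed span $\mathcal H_1$ of the blocks. For a block $\alpha$, define an operator acting on the right by $\Omega c(\alpha)=\alpha$ and

$$
(\alpha_1\cdots\alpha_r)\,c(\alpha)=\alpha_1\cdots\alpha_r\alpha+\langle\alpha_r,\alpha^\top\rangle\,\alpha_1\cdots\alpha_{r-1}.
$$

An empty chain stands for $\Omega$.

**Lemma A.2.** *If $\alpha_1,\dots,\alpha_k$ are blocks, and $\alpha$ is any shape or $\Omega$, then*

$$
\mathbb E\langle M_{\alpha_1}\cdots M_{\alpha_k},M_\alpha\rangle\to\langle\Omega c(\alpha_1)\cdots c(\alpha_k),\alpha\rangle .
$$

*Proof.* The case $\alpha=\Omega$ is trivial for $k=1$, and otherwise follows by moving the last factor to the other side. So let $\alpha$ be a shape, and put $L=k+1$ and $\alpha_L=\alpha^\top$. The trace glues the $L$ shapes in a cycle.

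*The count.* Fix a pattern of indices in which every edge is used at least twice. Call a vertex of $\alpha_l$ *new* if its index occurs in no earlier shape, *final* if it occurs in no later shape, and *middle* otherwise. No vertex is both new and final.

Suppose there are $N$ distinct indices and $m$ middle occurrences. Then $2N+m=\sum_l(v_l+2)$, so the pattern has order

$$
p^{N-1-\sum_l(v_l+1)/2}=p^{(L-2-m)/2}.
$$

For $1<l<L$, the terminal $s_l$ is not new and $t_l$ is not final. No edge of $\alpha_l$ joins a new vertex to a final one, because it would be used only once. So every $s_l$–$t_l$ path contains a middle vertex, and $m\ge L-2$.

In a surviving pattern, each such $\alpha_l$ has exactly one middle vertex. Since $\alpha_l$ is a block, that vertex is a terminal. If it is $s_l$, all other vertices are new, and we call the step a *push*. If it is $t_l$, all other vertices are final, and we call the step a *pop*. We count the first step as a push.

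*The structure.* We claim that after step $l<L$, the edges used once form a chain of pushed blocks from $s_1$ to $t_l$. Moreover, every other edge used so far has an endpoint that never recurs.

A push clearly preserves this. In a pop, each edge of $\alpha_l$ has a final endpoint, so it must belong to the chain. Conversely, every edge of the chain at a final vertex must belong to $\alpha_l$. Hence $\alpha_l$ consists of the connected component of $s_l$ in the chain with $t_l$ deleted, together with its edges to $t_l$.

The index $s_1$ recurs in $\alpha_L$, so it is not in that component. Thus $t_l$ is a junction of the chain or equals $s_1$. Since $\alpha_l$ is a block, it is the last block of the chain, reversed. This proves the claim.

Finally, $\alpha_L$ must coincide with the whole remaining chain. Conversely, each such sequence of pushes and pops, with a choice of isomorphisms, gives one surviving pattern. Summing their weights gives the formula. ∎

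### A.2 Two functional calculi

A sequence of random matrices $A$ *represents* $a\in\mathcal H$ if $\limsup_p\mathbb E\|A-M_{a'}\|^2\to0$ as finite combinations $a'$ tend to $a$. Expected inner products of such matrices converge to those of the vectors they represent.

We view $\mathcal H$ in two ways.

- The operators $c(n)$, for symmetric $n\in\mathcal H_1$, form a semicircular system under the vacuum state, with orthogonal vectors giving free variables [19, Lecture 7]. Let $\mathcal M$ be the real von Neumann algebra they generate. We identify $x\in L^2(\mathcal M)$ with $\Omega x$.
- The map $\alpha\mapsto\mathsf A_\alpha$ is an isometry. It identifies vectors orthogonal to $\Omega$ with centered random variables.

**Proposition A.3.** *Let $f$ be Lipschitz, and let all matrices be symmetric.*

*(a) If $A$ represents a self-adjoint $x\in L^2(\mathcal M)$, then $f(A)$ represents $f(x)$.*

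*(b) Suppose $A_1,\dots,A_k$ represent $a_1,\dots,a_k\perp\Omega$. Then a uniformly chosen off-diagonal entry of $\sqrt p\,(A_1,\dots,A_k)$ converges in law to $(a_1,\dots,a_k)$. If $\mathbb Ef(a_1,\dots,a_k)=0$, then $f[A_1,\dots,A_k]$ represents $f(a_1,\dots,a_k)$.*

*Proof.* (a) Let $q$ be a polynomial in finitely many finite symmetric combinations of blocks. Let $Q$ be the corresponding matrix and $x_q$ the corresponding operator. Expanding $\mathbb E\|Q-M_{x_q}\|^2$ by Lemmas A.1 and A.2 shows that it tends to zero.

If $q$ is symmetric, the expected spectral law of $Q$ converges with all moments to the compactly supported law of $x_q$. Approximating $f$ by polynomials shows that $f(Q)$ represents $f(x_q)$. A general $x$ is an $L^2$ limit of such $x_q$, and the Lipschitz bound passes to the limit.

(b) By Lemma A.1, the variables $\xi_{12}$ and $\sqrt pM_c(1,2)$, for finitely many components $c$, converge with all moments to $\xi$ and $z_c$. The same lemma shows that $\sqrt pM_\alpha(1,2)$ is within $o(1)$ in $L^2$ of the function of these variables that defines $\mathsf A_\alpha$.

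Polynomials in $(\xi,z)$ are dense in $L^2$, and each is a combination of $1$ and the $\mathsf A_\alpha$. This proves (b) for finite combinations of shapes. The Lipschitz bound again gives the general case. ∎

Let $\mathfrak b,g',g''$ now denote the single edges labeled $b(\xi_1),\xi_2,\xi_3$. They are represented by $B,G',G''$.

Let $\omega$ be the monotone map from the semicircle law to the limiting law of $D$. By the choice of $G'$, the matrix $W$ represents $\mathfrak w=\omega(g')$. Approximate $\omega$ in $L^2$, and then $\chi$ in $L^6$, by polynomials. Hölder's inequality then shows that $S$ represents $\mathfrak s$.

Let $\mathcal G$ be the closed span of $g'$, $g''$ and the series shapes. Let $\mathcal F=\mathcal H_1\ominus\operatorname{span}(\mathfrak b,g',g'')$. Then

$$
\mathcal H=\mathbb R\Omega\oplus\mathbb R\mathfrak b\oplus\mathcal G\oplus\mathcal F. \tag{6}
$$

As random variables, the elements of $\mathcal G$ are jointly Gaussian and independent of $\mathsf B$. As operators, the symmetric elements of $\mathcal F$ are semicircular and free from $(\mathfrak b,\mathfrak w)$.

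### A.3 Concentration and a decomposition lemma

We may take $O$ uniform on $SO(p)$. The law of $(G,G'',O)$ then satisfies a logarithmic Sobolev inequality with constant $C/p$ for the Frobenius metric [18, Theorem 5.16]. So $L$-Lipschitz functions are sub-Gaussian about their means with parameter $CL/\sqrt p$. Applying the Poincaré inequality to $f$ and $f^2$ also gives

$$
\mathbb Ef^4\le Cp^{-2}\,\mathbb E|\nabla f|^4\qquad\text{when }\mathbb Ef=0. \tag{7}
$$

Call a symmetric matrix $A(G,G'',W)$ *$L$-regular* if it is $L$-Lipschitz in $(G,G'',O)$ for the Frobenius metric, and is equivariant under conjugation by signed permutation matrices. Its off-diagonal entries are then centered, and its rows have identically distributed lengths.

**Lemma A.4.** *Let $A$ be $L$-regular with $L$ fixed, and suppose $\mathbb E\|A\|^2\to0$. For every $\epsilon>0$, with probability tending to one, $A=A'+A''$, where $A'$ has zero diagonal and*

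$$
\max_{i,j}|A'_{ij}|\le\epsilon/\sqrt p,\qquad\|A''\|_{\rm op}\le\epsilon .
$$

*Proof.* Assume $\epsilon\le1$. We first describe one step. Let $\delta=\mathbb E\|A\|^2\le\epsilon^2/4$, let $u(x)=\min(1,|x|/\epsilon)$, and put $N=A\,u(A)$. Then $N$ is $2L$-regular and $\|A-N\|_{\rm op}\le\epsilon$.

We have $N_{ij}=(Ae_i)^\top u(A)e_j$ and $|u(A)e_j|\le|Ae_j|/\epsilon$. Therefore

$$
|N_{ii}|\le|Ae_i|^2/\epsilon,\qquad|\nabla N_{ij}|\le(L/\epsilon)\,(|Ae_i|+|Ae_j|).
$$

The length $|Ae_i|$ is $L$-Lipschitz with second moment $\delta$. So $\max_i|N_{ii}|\le\epsilon$, except with probability $2p\,e^{-cp\epsilon^2/L^2}$. By (7),

$$
\mathbb E(\sqrt pN_{12})^4\le CL^4\epsilon^{-4}(\delta+L^2/p)^2 .
$$

Put $A_+=\mathrm{ST}_\epsilon[N]$. This matrix is $2L$-regular, and

$$
\mathbb E\|A_+\|^2\le CL^4\epsilon^{-6}(\delta+L^2/p)^2 .
$$

The difference $A-A_+$ is the sum of a matrix of operator norm at most $2\epsilon$ and a zero-diagonal matrix with entries at most $\epsilon/\sqrt p$.

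Now repeat the step, with tolerance $2^{-k}\epsilon$ and Lipschitz constant $2^kL$ at stage $k\ge0$. For a constant $K=K(L,\epsilon)\ge4/\epsilon^2$, the successive mean squares satisfy

$$
\delta_{k+1}\le K^{k+1}\max(\delta_k,1/p)^2 .
$$

While $\delta_k\ge1/p$, the numbers $x_k=K^{k+2}\delta_k$ obey $x_{k+1}\le x_k^2$. Also $x_0\le e^{-1}$ for large $p$. So the hypothesis of each step holds, and $\delta_k<1/p$ after $O(\log\log p)$ steps.

One further step leaves a remainder whose expected squared Frobenius norm is at most $(\log p)^{O(1)}/p$. Its operator norm thus tends to zero in probability. The exceptional probabilities sum to $o(1)$, and the tolerances sum to $O(\epsilon)$. Rescaling $\epsilon$ completes the proof. ∎

## Appendix B. Fixed-point equations

This appendix proves existence and positivity in Proposition 2.1. Uniqueness is shown at the end of Appendix C.

### B.1 Existence

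Work with $T\in L^2(\mathsf B,\mathsf Z)$ and with positive $\mathfrak y$ in $L^2$ of the algebra generated by $\mathfrak b,\mathfrak g,\mathfrak w$. Let $Q$ project onto the orthogonal complement of $\{\mathsf B,\mathsf Z\}$, and $P$ onto that of $\{1,\mathfrak b,\mathfrak g\}$. Consider the convex program

$$
\begin{gathered}
\text{minimize}\quad\lambda\mathbb E|T|+\tau(\mathfrak s\mathfrak y)-\tau(\log\mathfrak y)\\
\text{subject to}\quad\mathbb ET\mathsf B=\tau(\mathfrak y\mathfrak b),\qquad\|P\mathfrak y\|\le\mathbb ET\mathsf Z,\qquad\|QT\|\le\tau(\mathfrak y\mathfrak g).
\end{gathered}
$$

*A minimizer exists.* For a feasible pair, put $\ell=\mathbb E|T|$ and $y=\tau(\mathfrak y)$. We have $\|QT\|\le2y$, and $T-QT$ lies in a two-dimensional space. Hence $\|T\|\le C(\ell+y)$. The constraints give the same bound for $\|\mathfrak y\|$.

Since $\mathfrak s\perp\mathfrak g$, the constraints also give

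$$
\tau(\mathfrak s)\,y\le\tau(\mathfrak s\mathfrak y)+C\big(|\mathbb ET\mathsf B|+|\mathbb ET\mathsf Z|\big).
$$

Truncating $\mathsf B$ and $\mathsf Z$ bounds the last bracket by $C_\epsilon\ell+\epsilon\|T\|$. For small $\epsilon$ we obtain $y\le C(\ell+\tau(\mathfrak s\mathfrak y))$. The objective is therefore at least $c(\ell+y)-\log y$. Its feasible sublevel sets are bounded, closed and convex, so it has a minimizer $(T,\mathfrak y)$.

*Optimality conditions.* The points $T=\mathsf Z+c\mathsf B$ and $\mathfrak y=1+\mathfrak g/4$ show that the program stays feasible under small perturbations of its three constraints. So there are Lagrange multipliers $k_0\in\mathbb R$ and $k_1,k_2\ge0$, with

$$
U:=k_0\mathsf B+k_1\mathsf Z-k_2e_2\in\lambda\,\partial|T|,\qquad \mathfrak u:=\mathfrak y^{-1}-\mathfrak s=k_0\mathfrak b+k_1e_1-k_2\mathfrak g. \tag{8}
$$

Here $e_1$ and $e_2$ lie in the ranges of $P$ and $Q$. They equal $P\mathfrak y/\|P\mathfrak y\|$ and $QT/\|QT\|$ whenever these are defined.

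*Nondegeneracy.* We proceed in four steps.

1. The quantities $k_1$ and $\mathbb ET\mathsf Z$ cannot both vanish. Otherwise $P\mathfrak y=0$, and (8) would place $\mathfrak s$, hence $\mathfrak w$, in the algebra generated by $\mathfrak b$ and $\mathfrak g$. By freeness $\mathfrak w$ would be a scalar.

2. We have $k_2>0$. If $k_2=0$, boundedness of $U$ forces $k_1=0$. Then $\mathfrak y^{-1}=\mathfrak s+k_0\mathfrak b$, so $\tau(\mathfrak y\mathfrak g)=0$ and $QT=0$. Thus $T$ is linear in $(\mathsf B,\mathsf Z)$. It vanishes on the event $|k_0\mathsf B|<\lambda$, which has positive probability. Hence $\mathbb ET\mathsf Z=0$, contrary to step 1.

3. We have $QT\ne0$. Otherwise complementary slackness gives $\tau(\mathfrak y\mathfrak g)=0$. The automorphism $\mathfrak g\mapsto-\mathfrak g$ then sends $\mathfrak y$ to another minimizer of the Lagrangian, which is strictly convex in $\mathfrak y$. So it fixes $\mathfrak y$, and $\tau(\mathfrak y^{-1}\mathfrak g)=0$. But (8) says that this trace equals $-k_2$.

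4. Put $\gamma=k_2/\|QT\|$. By (8), $\mathsf R=T+U/\gamma$ has the form $\mu\mathsf B+\sigma\mathsf Z$, and $T=\mathrm{ST}_{\lambda/\gamma}(\mathsf R)$. Stein's identity gives
$$
\mathbb ET\mathsf Z=\sigma\,\mathbb P(|\mathsf R|>\lambda/\gamma),\qquad k_1=\mathbb EU\mathsf Z=\gamma\sigma\,\mathbb P(|\mathsf R|\le\lambda/\gamma).
$$
Both are nonnegative, so step 1 gives $\sigma>0$. Both are then positive, and complementary slackness gives $\|P\mathfrak y\|=\mathbb ET\mathsf Z>0$.

*Conclusion.* Put $\zeta=k_1/\|P\mathfrak y\|$ and $\theta=\tau(\mathfrak y)$. Then $\mathfrak x=\zeta\mathfrak y-\mathfrak u$ has the form $\zeta\theta+\nu\mathfrak b+\rho\mathfrak g$, and $\mathfrak y=\phi(\mathfrak x-\mathfrak s)$. Also $\mathsf X=\zeta T-U$ and $\mathfrak r=\mathfrak y+\mathfrak u/\gamma$.

All three constraints hold with equality. Together with (8), they give

$$
\mathbb E\mathsf X\mathsf Z=\tau(\mathfrak r\mathfrak g)=0,\qquad\|Q\mathsf X\|=\eta\|QT\|=\rho,\qquad\|P\mathfrak r\|=\tfrac\eta\gamma\|P\mathfrak y\|=\sigma,
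$$

$$
\mathbb E\mathsf X\mathsf B=\tau(\mathfrak x\mathfrak b),\qquad\tau(\mathfrak r\mathfrak b)=\mathbb E\mathsf R\mathsf B,\qquad\tau(\mathfrak r)=\theta .
$$

These are the equations (5). ∎

### B.2 Two identities and positivity of $\mu$

Consider any solution of (5). By Stein's identity, the first equation of (5a) says $\mathbb P(\mathsf T\ne0)=\gamma/\eta$.

The divided difference of $\phi$ at $(x,y)$ is $(\zeta+1/(\phi(x)\phi(y)))^{-1}$. Let $\Lambda$ be the law of $\mathfrak t$. Integration by parts for the semicircular variable $\mathfrak g$ turns the first equation of (5b) into

$$
\iint\frac{\eta}{\zeta+1/(xy)}\,\Lambda(dx)\Lambda(dy)=1. \tag{9}
$$

To compute $\mu$, realize $\mathfrak b$ and $\mathfrak g$ as limits of independent scaled GOE matrices $B$ and $G$. Put $\Theta=\phi(\zeta\theta I+\nu B+\rho G-S)$, with eigenvalues $\theta_k$.

Given $B$, the law of $S$ is that of $CWC^\top$ for any $C$ with $CC^\top=\Sigma$. When differentiating a conditional expectation in $B$ along a direction $H$, we may therefore use $\dot S=-\frac12(\Sigma HS+SH\Sigma)$. This is valid outside the exponentially unlikely event on which $\chi$ is truncated.

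Gaussian integration by parts now gives

$$
\mathbb E\langle B,\Theta\rangle=\frac{\beta^2}{p^2}\,\mathbb E\sum_{k,l}\frac{\nu+\Sigma_{kk}S_{ll}}{\zeta+1/(\theta_k\theta_l)}+o(1),
$$

where entries are taken in the eigenbasis of $\Theta$. The omitted cross terms are $O(1/p)$. Using (9) and the second equation of (5b), we get

$$
\mu=\frac\eta\gamma\lim_p\frac1{p^2}\,\mathbb E\sum_{k,l}\frac{\Sigma_{kk}S_{ll}}{\zeta+1/(\theta_k\theta_l)} .
$$

All terms are nonnegative. With probability tending to one, $\theta_k$, $\Sigma_{kk}$ and $p^{-1}\operatorname{tr}S$ are bounded below by a positive constant. Hence $\mu>0$. ∎

## Appendix C. Proofs for Spectrum-Aware Debiasing

Fix any solution of (5).

### C.1 The oracle VAMP iteration

Let $\bar\phi$ be $\phi$ with its argument clipped to a compact interval containing the spectrum of $\mathfrak x-\mathfrak s$. Start from $Z^0=\sigma G''$, and for $t\ge0$ set

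$$
\begin{aligned}
R^t&=\mu B+Z^t,& T^t&=\theta I+\mathrm{ST}_{\lambda/\gamma}[R^t],& U^t&=\gamma(R^t+\theta I-T^t),\\
X^t&=\zeta T^t-U^t,&\Theta^t&=\bar\phi(X^t-S),&V^t&=(\Theta^t)^{-1}-S.
\end{aligned}
$$

Let $Z^{t+1}$ be the off-diagonal part of $\Theta^t+V^t/\gamma-\mu B$. Put $N^t=X^t-\zeta\theta I-\nu B$.

Each of these matrices is $L_t$-regular, with $L_t$ independent of $p$. The pair $(T^t,U^t)$ satisfies (4) exactly. The spectrum of $\Theta^t$ lies in an interval $[1/C_0,C_0]$ that does not depend on $t$ or $p$.

**Lemma C.1 (State evolution).** *For each $t$, $Z^t$ represents a vector $z_t\in\mathcal G$ of norm $\sigma$, and $N^t$ represents a vector $n_t\in\mathcal F$ of norm $\rho$. Moreover $\Theta^t$ represents $\phi(\zeta\theta+\nu\mathfrak b+n_t-\mathfrak s)$, and $\Theta^t+V^t/\gamma$ represents $\theta+\mu\mathfrak b+z_{t+1}$.*

*Proof.* The claim about $Z^0$ is clear. Suppose it holds for $Z^t$. By Proposition A.3(b), $N^t$ represents a copy $n_t$ of $\mathsf X-\nu\mathsf B$, which is centered by symmetry. By (5a), it has norm $\rho$ and is orthogonal to $\mathfrak b$ and $z_t$.

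Every element of $\mathcal G$ is a multiple of $z_t$ plus a centered Gaussian independent of $(z_t,\mathsf B)$. Hence $n_t\perp\mathcal G$, and $n_t\in\mathcal F$ by (6).

It follows that $(n_t/\rho,\mathfrak b,\mathfrak w)$ is a copy of $(\mathfrak g,\mathfrak b,\mathfrak w)$. By Proposition A.3(a), $\Theta^t$ and $\Theta^t+V^t/\gamma$ represent the corresponding copies of $\mathfrak t$ and $\mathfrak r$.

Let $z_{t+1}$ be that copy of $\mathfrak r-\theta-\mu\mathfrak b$. By (5b), it has norm $\sigma$ and is orthogonal to $\Omega$, $\mathfrak b$ and $n_t$. It belongs to the algebra generated by $n_t,\mathfrak b,g'$, so its component in $\mathcal H_1$ lies in their span. That component is therefore a multiple of $g'$, and $z_{t+1}\in\mathcal G$. Removing the diagonal of a matrix removes only the component along $\Omega$, so $Z^{t+1}$ represents $z_{t+1}$. ∎

**Lemma C.2 (Cauchy convergence).** *The norms $\|z_{t+1}-z_t\|$ and $\|n_{t+1}-n_t\|$ decay geometrically.*

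*Proof.* Let $\delta z,\delta n,\delta T,\delta\Theta$ be the differences between the represented vectors at steps $t$ and $t-1$. Put $\delta z_+=z_{t+1}-z_t$.

We have $\delta n=\eta\,\delta T-\gamma\,\delta z$, and $\delta n\perp\delta z$ by (6). Soft thresholding is firmly nonexpansive, so

$$
\|\delta T\|^2\le\langle\delta T,\delta z\rangle=(\gamma/\eta)\|\delta z\|^2 .
$$

Hence $\|\delta n\|^2=\eta^2\|\delta T\|^2-\gamma^2\|\delta z\|^2\le\gamma\zeta\|\delta z\|^2$.

Likewise $\gamma\,\delta z_+=\eta\,\delta\Theta-\delta n$, and $\delta z_+\perp\delta n$. We also have $\delta n=\zeta\,\delta\Theta-\delta(\Theta^{-1})$. On matrices bounded by $C_0$, the map $\Theta\mapsto-\Theta^{-1}$ is strongly monotone with constant $c=\min(C_0^{-2},\gamma/2)$. Thus

$$
(\zeta+c)\|\delta\Theta\|^2\le\langle\delta\Theta,\delta n\rangle=\|\delta n\|^2/\eta .
$$

This gives $\gamma^2\|\delta z_+\|^2=\eta^2\|\delta\Theta\|^2-\|\delta n\|^2\le\frac{\gamma-c}{\zeta+c}\|\delta n\|^2$. Combining the two bounds,

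$$
\|\delta z_+\|^2\le\frac{\zeta(\gamma-c)}{\gamma(\zeta+c)}\,\|\delta z\|^2 ,
$$

and the factor is less than one. ∎

### C.2 Result A: distributional characterization

Abbreviate $(\Theta,V)=(\Theta^t,V^t)$ and $(T,U)=(T^{t+1},U^{t+1})$. Call a random quantity *negligible* if it tends to zero in probability when first $p\to\infty$ and then $t\to\infty$. Write $\operatorname{av}$ for the average over $i<j$.

By Lemma C.1, the matrices $T+U/\gamma$ and $\Theta+V/\gamma$ represent the same vector. The difference of $\zeta T-U$ and $\zeta\Theta-V$ represents $n_{t+1}-n_t$. Therefore $T-\Theta$ represents

$$
e_t=(n_{t+1}-n_t)/\eta\in\mathcal F,
$$

and $V-U$ represents $\gamma e_t$. In particular, $\|T-\Theta\|$ and $\|V-U\|$ are negligible.

**Lemma C.3.** *The quantities $p^{-1}\|\hat\Theta-\Theta\|_*$, $p^{-1}\|\hat U-V\|_*$, $p^{-1}\log\det(\Theta^{-1}\hat\Theta)$ and $\langle\hat\Theta-T,\hat U-U\rangle$ are negligible.*

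*Proof.* Let $\ell_1,\dots,\ell_p$ be the eigenvalues of $\Theta^{-1}\hat\Theta$. Put

$$
\mathcal D=-\langle\hat\Theta-\Theta,\hat U-V\rangle=\frac1p\sum_k\Big(\ell_k+\frac1{\ell_k}-2\Big),\qquad\mathcal D'=\langle\hat\Theta-T,\hat U-U\rangle .
$$

By (4), every term of $\mathcal D'$ is nonnegative. Expanding gives

$$
\mathcal D+\mathcal D'=\langle\hat\Theta,V-U\rangle-\langle\Theta,V-U\rangle+\langle\Theta-T,\hat U-U\rangle. \tag{10}
$$

The last two terms are negligible, because $\|\Theta\|\le C_0$ and $\|\hat U-U\|\le2\lambda$. The first needs more care, since we have no bound on $\|\hat\Theta\|$.

Fix $\epsilon>0$, and take $t$ so large that $2\gamma\|e_t\|\le\epsilon$. The semicircular variable $\gamma e_t$ then has spectrum in $[-\epsilon,\epsilon]$. So the regular matrix $\mathrm{ST}_\epsilon(V-U)$, defined by the spectral calculus, represents zero. By Lemma A.4, with probability tending to one,

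$$
V-U=A'+A'',\qquad A'_{ii}=0,\qquad\max_{i,j}|A'_{ij}|\le\epsilon/\sqrt p,\qquad\|A''\|_{\rm op}\le2\epsilon .
$$

The identity $\langle\hat\Theta,S+\hat U\rangle=1$ and (4) give $p^{-3/2}\sum_{i\ne j}|\hat\Theta_{ij}|\le1/\lambda$. Also $p^{-1}\operatorname{tr}\hat\Theta\le C_0(2+\mathcal D)$. Hence

$$
\langle\hat\Theta,V-U\rangle\le\epsilon/\lambda+2\epsilon C_0(2+\mathcal D).
$$

For small $\epsilon$, the multiple of $\mathcal D$ is absorbed into the left side of (10). So $\mathcal D$ and $\mathcal D'$ are negligible.

By Cauchy–Schwarz, the averages of $|\ell_k-1|$, $|\ell_k^{-1}-1|$ and $|\log\ell_k|$ are at most $\sqrt{\mathcal D(2+\mathcal D)}$. Since $\hat U-V=\hat\Theta^{-1}-\Theta^{-1}$ and $\Theta$ is well conditioned, the remaining claims follow. ∎

A small nuclear norm does not by itself control entries on the scale $p^{-1/2}$. The next lemma supplies that control. Put $\Delta=\sqrt p\,(\hat\Theta-T)$ and $\Delta'=\sqrt p\,(\hat U-U)$.

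**Lemma C.4.** *The quantities $\operatorname{av}(1\wedge|\Delta_{ij}|)$ and $\operatorname{av}(1\wedge|\Delta'_{ij}|)$ are negligible.*

*Proof.* Write $r^t=\sqrt pR^t$ and $d=\lambda/(3\gamma)$. The conditions (4) imply

$$
\Delta_{ij}\Delta'_{ij}\ge\gamma d\,|\Delta_{ij}|\ \ \text{if }|r^{t+1}_{ij}|\le2d,\qquad
\Delta_{ij}\Delta'_{ij}\ge d\,|\Delta'_{ij}|\ \ \text{if }|r^{t+1}_{ij}|\ge4d. \tag{11}
$$

Choose a Lipschitz function $h:\mathbb R\to[0,1]$ supported in $[-d,d]$, with $\mathbb Eh(\mathsf R)>0$. Fix an iteration $s$, and put $q=\mathbb Eh(r^s_{12})$, so that $q\to\mathbb Eh(\mathsf R)$.

By regularity, the centered vector $(q-h(r^s_{ij}))_{i<j}$ is sub-Gaussian with a constant $C_s$ independent of $p$. Talagrand's comparison inequality [27, Corollary 8.6.3] states that the expected supremum of such a vector over any set is at most $CC_s$ times that of a standard Gaussian vector.

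The map $A\mapsto(1\wedge\sqrt p\,|A_{ij}|)_{i<j}$ is $\sqrt p$-Lipschitz. The Sudakov–Fernique inequality therefore gives

$$
\mathbb E\sup_{\|A\|_*\le\epsilon p}\operatorname{av}\Big[(q-h(r^s_{ij}))\,(1\wedge\sqrt p\,|A_{ij}|)\Big]\le\frac{CC_s}{p}\,\mathbb E\sup_{\|A\|_*\le\epsilon p}\operatorname{tr}(GA)\le C'C_s\epsilon .
$$

Apply this to $A=\hat\Theta-\Theta$, using Lemma C.3 and the negligibility of $\|T-\Theta\|$. For each fixed $s$, up to a negligible error,

$$
q\operatorname{av}(1\wedge|\Delta_{ij}|)\le\operatorname{av}\big[h(r^s_{ij})(1\wedge|\Delta_{ij}|)\big]\le\frac{\operatorname{av}(\Delta_{ij}\Delta'_{ij})}{\gamma d}+\frac{\operatorname{av}(r^s_{ij}-r^{t+1}_{ij})^2}{d^2}.
$$

The second inequality uses (11). The first term on the right is negligible by Lemma C.3. The expectation of the second tends to $\|z_s-z_{t+1}\|^2/d^2$, which by Lemma C.2 is uniformly small for $t\ge s$ and large $s$. Letting $s\to\infty$ proves the first claim.

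For the second claim, take $h$ supported in $\{|x|\ge5d\}$ and $A=\hat U-V$, and use the other half of (11). ∎

*Proof of Theorem 3.1.* By Lemma C.1, Proposition A.3(b) and concentration, the empirical law of $\sqrt p\,(R^t_{ij},B_{ij})$ converges to that of $(\mathsf R,\mathsf B)$ for each $t$. Off the diagonal,

$$
\sqrt p\,(\hat\Theta+\hat U/\gamma)-r^{t+1}=\Delta+\Delta'/\gamma .
$$

So Lemma C.4 transfers the limit to $\hat\Theta+\hat U/\gamma$. By (4), the off-diagonal part of $\hat\Theta$ is $\mathrm{ST}_{\lambda/\gamma}[\hat\Theta+\hat U/\gamma]$. Since $\mathsf R$ has no atoms, $\hat s$ converges too. This proves (a).

For each $t$, Lemma C.1, Proposition A.3(a) and concentration give the limits in (b) with $\Theta^t$ in place of $\hat\Theta$. The sum of the distances between the ordered eigenvalues of two symmetric matrices is at most the nuclear norm of their difference. Also $\Sigma$ is bounded. So Lemma C.3 transfers both limits to $\hat\Theta$. ∎

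### C.3 Result B: consistent estimation and inference

*Proof of Theorem 3.3.* Substitute a fixed $a>0$ for $\widehat{\mathsf{adj}}$ in (3). By Theorem 3.1, the left side converges to

$$
\iint\frac{\eta}{\zeta+\gamma/(axy)}\,\Lambda(dx)\Lambda(dy).
$$

This is strictly increasing in $a$, and it equals one at $a=\gamma$ by (9). Monotonicity gives $\widehat{\mathsf{adj}}\to\gamma$.

Since $\sqrt p\,|\hat U_{ij}|\le\lambda$, replacing $\gamma$ by $\widehat{\mathsf{adj}}$ changes the scaled entries uniformly by $o(1)$. The empirical limit now follows from Theorem 3.1(a). The model and the estimator are permutation equivariant, so the law of a fixed pair is the expected empirical law. ∎

*Proof of Corollary 3.5.* Theorems 3.1 and 3.3 and Lemma C.3 give consistency of $\hat\gamma$, $\hat\zeta$ and $\hat\theta$.

Next, $\hat m\to m=\tau((1+\mathfrak b)^{-1})$. The semicircle law gives $m=1+\beta^2m^2$, so $\hat\beta\to\beta$.

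By Lemmas C.1 and C.3, $\hat X$ is negligibly far, in normalized nuclear norm, from $\nu B+N^t$. This matrix represents the semicircular variable $\nu\mathfrak b+n_t$. Consequently

$$
\langle\hat X,S\rangle\to\nu\,\tau(\mathfrak b\mathfrak s)=\nu(1-m),\qquad p^{-1}\|\hat X\|_*\to\frac8{3\pi}\sqrt{\nu^2\beta^2+\rho^2}.
$$

Thus $\hat\nu$ and $\hat\rho$ are consistent. The traces in (5b) are continuous in the parameters, so $\hat\mu$ and $\hat\sigma$ are consistent as well.

The remaining statements follow from the empirical limits, because $\mathsf Z$ and $\mathsf R$ have no atoms. Those limits extend to the indicator of $B_{ij}=0$. Indeed, by the law of large numbers, the fraction of pairs with $0<\sqrt p\,|B_{ij}|<\epsilon$ vanishes as $p\to\infty$ and then $\epsilon\to0$. ∎

*Uniqueness in Proposition 2.1.* The proofs above apply to every solution of (5). The limits of $\widehat{\mathsf{adj}}$ and $\hat s$ therefore determine $\gamma$ and $\zeta$. The limiting spectral law determines $\theta$, and the law of $(\mathsf R,\mathsf B)$ determines $\mu$ and $\sigma$. Finally, (5a) determines $\nu$ and $\rho$. ∎
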